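\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\cala{{\mathcal A}}
\newcommand\calb{{\mathcal B}}
\newcommand\calm{{\mathcal M}}
\newcommand\caln{{\mathcal N}}
\newcommand\cals{{\mathcal S}}
\newcommand\calg{{\mathcal G}}
\newcommand\tr{\operatorname{Tr}}
\newcommand\ot{\otimes}
\newcommand\e{\varepsilon}
\newcommand\E{{\mathbb E}}

\begin{document}

\title{Choi functionals and Bell inequalities for distant regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vacuum of a quantum field, restricted to two distant regions, is the Choi functional of a map between
von Neumann algebras. We show that it violates Bell inequalities at every distance, without any filtering.
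For two wedges at distance $a$ in a theory with wedge duality and mass gap $m$, the maximal violation of the CHSH
inequality lies between $ce^{-Cma}$ and $4e^{-ma}$. This answers a question in the list of open problems of
Kr\"uger and Werner. For any two spacelike separated regions, however small, we obtain the violation of a Bell
inequality with many settings, under a mild condition on the energy which holds for the massive free field and for
dilation covariant theories. In both cases and for every $k$, the inequality can be chosen to hold for all
functionals with Schmidt number at most $k$, and so for the Choi functionals of all $k$-superpositive maps.
\end{abstract}
\maketitle

\section{Introduction}

A linear map between matrix algebras may be read as a functional on a tensor product through its Choi matrix
\cite{choi}, and properties of the map then become properties of entanglement. Thus a completely positive map is
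entanglement breaking exactly when its Choi matrix is separable \cite{hsr}, and it is $k$-superpositive exactly when
its Choi matrix has Schmidt number at most $k$ \cite{ssz,th}. Han, Kye and St\o rmer \cite{hks} carried this
correspondence over to a factor $\calm$ with a separating and cyclic unit vector $x_0$. For a map
$\phi:\calm\to\calm$, they considered the functional
$$
\varrho_\phi(A'B)=(A'\phi(B)x_0|x_0),\qquad A'\in\calm',\ B\in\calm,
$$
which we call the {\sl Choi functional} of $\phi$. Their results on Schmidt numbers are confined to factors of
type I. See also \cite{kk,mr,lssw} for entanglement and cones of maps in infinite dimensions.

The main examples beyond type I come from quantum field theory, where the vacuum is separating and cyclic by the
theorem of Reeh and Schlieder \cite{rs}. Let $\calm$ be the algebra of a wedge, and let $\phi_a$ be the translation by
a distance $a$ into the wedge. Then the Choi functional of $\phi_a$ is the vacuum state on two opposite wedges at
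distance $a$. Summers and Werner \cite{sw87,sw87b,sw95} showed that it violates the CHSH inequality \cite{chsh}
maximally when $a=0$, that a violation persists for small $a$, and that the violation is $O(e^{-ma})$ in the presence
of a mass gap $m$. At arbitrary distance, the vacuum is known to be entangled \cite{hc} and distillable \cite{vw},
and a violation appears after local filtering \cite{rrs}. See \cite{hs} for estimates of its entanglement.
None of these properties implies that the state itself violates a Bell inequality, because states with local hidden
variable models may have all of them \cite{hqbb,popescu}. Problem 12 in the list of Kr\"uger and Werner \cite{kw}
asks whether the vacuum violates the CHSH inequality for regions arbitrarily far apart, with the massive free scalar
field as the test case. We do not know of an earlier answer.

In this paper we answer this question in the affirmative. In Section \ref{sec_a}, we give two families of Bell
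inequalities which hold for all functionals with Schmidt number at most $k$. The first one reduces to the CHSH
inequality when $k=1$. We show in Section \ref{sec_b} that the Choi functional of $\phi_a$ violates the first
inequality for every $a$ and $k$ (Theorem \ref{wedge}). No particular model is involved: we use only the
translations, the modular theory of $\calm$ and the mass gap. It follows that the maximal CHSH value $\beta(a)$ satisfies
$$
2+ce^{-Cma}\le\beta(a)\le 2+4e^{-ma},\qquad a>0,
$$
where $c>0$ depends on the theory and $C$ is an absolute constant. Sufficiently large bounded regions inside the wedges
also give a violation.

In Section \ref{sec_c}, we turn to regions of arbitrary size. We show that the second inequality is violated between
{\sl any} two spacelike separated nonempty open regions, for every $k$ (Theorem \ref{local}). The only assumption
beyond locality and positivity of the energy is that one bit can be written in a region of size $\lambda$ with energy
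subexponential in $1/\lambda$. We verify this in Section \ref{sec_d} for the massive free field and for dilation
covariant theories. Whether the CHSH inequality itself is violated between small distant regions remains open.

Both proofs use events of very small probability, an idea which goes back to Eberhard \cite{eberhard} and Hardy
\cite{hardy}. The link between such events and communication complexity is due to Massar \cite{massar}. Our second
inequality is a variant of the hidden matching problem \cite{bjk}, and its proof follows the Fourier argument of
\cite{brsw,gkkrw}. Bell inequalities which test the dimension were introduced in \cite{bpagms}, and the remote
preparation of states of free fields was studied in \cite{bkr}.

Inner products $(\,\cdot\,|\,\cdot\,)$ are linear in the first variable. We write $\omega_{x,x}$ for the functional
$X\mapsto(Xx|x)$, and $\omega=\omega_{x_0,x_0}$. An {\sl effect} is an operator $p$ with $0\le p\le I$, and $\E$ denotes
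the uniform average over a finite set.

\section{Schmidt numbers and Bell inequalities}\label{sec_a}

Let $\cala$ and $\calb$ be von Neumann algebras. In the algebraic tensor product $\cala\ot\calb$, we write $AB$ for
$A\ot B$, and identify $A$ with $A\ot I$ and $B$ with $I\ot B$. We denote by $\cals_k$ the smallest convex cone of
functionals on $\cala\ot\calb$ which is closed under pointwise limits and contains
$$
\omega_{x,x}\circ(\alpha\ot\alpha'),\qquad x\in\mathbb C^k\ot\mathbb C^k,
$$
for all unital completely positive maps $\alpha:\cala\to M_k$ and $\alpha':\calb\to M_k$. When $\calm$ is a factor of
type I, a vector of Schmidt rank at most $k$ gives such a functional on $\calm'\ot\calm$, with compressions for $\alpha$ and
$\alpha'$. So our cone contains the cone $\cals_k$ of \cite[Section 5]{hks}, and it contains the Choi functional of every
$k$-superpositive map by \cite[Proposition 6.1]{hks}.

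The two inequalities below hold for all algebras and all choices of effects. If a state violates one of them, then it
gives a finite table of probabilities which no element of $\cals_k$ can reproduce, whatever algebras and effects are used.
For $k=1$, this says that the table has no local hidden variable model. In both proofs we may assume that
$\cala=\calb=M_k$ and $\varrho=\omega_{x,x}$ with a unit vector $x$, because the inequalities are linear in $\varrho$ and
unital completely positive maps preserve the hypotheses.

\begin{proposition}\label{bell1}
Suppose that $p,p_0,\dots,p_k\in\cala$ and $q_0,\dots,q_k\in\calb$ are effects with $\sum_{i=0}^kp_i\le I$. Then every
$\varrho\in\cals_k$ satisfies
\begin{equation}\label{ineq1}
\varrho(p)\le\sum_{i=0}^k\varrho\big(p(I-q_i)+(I-p_i)q_i\big).
\end{equation}
\end{proposition}

\begin{proof}
Put $c_i=\max\{0,1-\tr p_i\}$. We have $I-p_i\ge c_iI$, and $\sum_ic_i\ge1$ because $\sum_i\tr p_i\le k$. If $j$
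minimizes $\varrho(q_j)$, then
$$
\sum_i\varrho((I-p_i)q_i)\ge\sum_ic_i\varrho(q_i)\ge\varrho(q_j)\ge\varrho(pq_j)=\varrho(p)-\varrho(p(I-q_j)).
$$
The remaining terms in (\ref{ineq1}) are nonnegative.
\end{proof}

When $k=1$, the right side of (\ref{ineq1}) does not increase if we replace $p_1$ by $I-p_0$. With this choice, we put
$A_1=2p-I$, $A_2=2p_0-I$, $B_1=2q_0-I$ and $B_2=2q_1-I$, to get
\begin{equation}\label{chsh}
A_1(B_1+B_2)+A_2(B_1-B_2)=2I+4p-4\sum_{i=0}^1\big(p(I-q_i)+(I-p_i)q_i\big).
\end{equation}
So (\ref{ineq1}) is the CHSH inequality in this case.

For an even number $n$, we denote by $\calg_n$ the set of all real symmetric $n\times n$ matrices $g=[g_{ij}]$ with zero
diagonal which have exactly one nonzero entry, equal to $\pm1$, in each row. These are the perfect matchings of $n$ points
with a sign on each pair. Every $g\in\calg_n$ is a unitary, and we have
\begin{equation}\label{match}
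\E_g\, g_{ij}\,g=\frac1{n-1}(e_{ij}+e_{ji}),\qquad i\ne j,
\end{equation}
with the matrix units $e_{ij}$.

\begin{proposition}\label{bell2}
Suppose that $p_\sigma\in\cala$ is an effect for each $\sigma\in\{-1,1\}^n$, and $B_g\in\calb$ is a self-adjoint
contraction for each $g\in\calg_n$. Then every $\varrho\in\cals_k$ satisfies
\begin{equation}\label{ineq2}
\E_{\sigma,g}\,(g\sigma|\sigma)\,\varrho(p_\sigma B_g)\le
\frac{8k^2s}{\sqrt n}\big(\E_\sigma\,\varrho(p_\sigma)+e^{-s}\varrho(I)\big),\qquad s\ge2.
\end{equation}
\end{proposition}

\begin{proof}
There is a positive matrix $F(\sigma)\in M_k$ with $\varrho(p_\sigma B)=\tr(F(\sigma)B)$ for all $B\in M_k$, and its trace is
$\varrho(p_\sigma)$. So each entry $f$ of $F$ satisfies $|f|\le1$ and $\E_\sigma|f(\sigma)|\le\mu$, where
$\mu=\E_\sigma\,\varrho(p_\sigma)$. The entries of $B_g$ have modulus at most one. Therefore, the left side of
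(\ref{ineq2}) is at most the sum of the numbers $\E_g|\E_\sigma f(\sigma)(g\sigma|\sigma)|$ over the $k^2$ entries $f$.

We write $\hat f(S)=\E_\sigma f(\sigma)\prod_{i\in S}\sigma_i$. By (\ref{match}) and the Cauchy--Schwarz inequality, we have
$$
\E_g|\E_\sigma f(\sigma)(g\sigma|\sigma)|=2\,\E_g\Big|\sum_{i<j}g_{ij}\hat f(\{i,j\})\Big|
\le\frac2{\sqrt{n-1}}\Big(\sum_{|S|=2}|\hat f(S)|^2\Big)^{1/2}.
$$
Bonami's inequality \cite{bonami} states that $\sum_S(t-1)^{|S|}|\hat f(S)|^2\le(\E|f|^t)^{2/t}$ for $1<t\le2$. We take
$t=s/(s-1)$, to see that the last square root is at most $s\mu^{1-1/s}$. Considering the cases $\mu\ge e^{-s}$ and
$\mu<e^{-s}$, we get $\mu^{1-1/s}\le e(\mu+e^{-s})$. Finally, we note that $2e/\sqrt{n-1}\le8/\sqrt n$.
\end{proof}

The CHSH inequality and (\ref{ineq2}) involve only measurements with two outcomes, and they are affine in each effect
separately. So a violation by the restriction of a vector state to two commuting von Neumann algebras can always be
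achieved with projections, which are the extreme effects.

\section{Translations of type III factors}\label{sec_b}

We begin with a condition under which orthogonal vectors are distinguished by a given algebra. It is a form of
Uhlmann's theorem \cite{uhlmann}. We use the Powers--St\o rmer inequality \cite{araki,ps}: the vectors in the natural cone
which represent two normal positive functionals $\psi_1,\psi_2$ are at distance at most $\|\psi_1-\psi_2\|^{1/2}$.

\begin{lemma}\label{distinguish}
Suppose that $\cala$ is a von Neumann algebra on $H$, and unit vectors $x_0,f_0,\dots,f_k\in H$ satisfy
$$
|(Wf_i|f_j)-\delta_{ij}\,\omega(W)|\le\theta\|W\|,\qquad W\in\cala',\ 0\le i,j\le k.
$$
Then there are effects $p_0,\dots,p_k\in\cala$ with $\sum_ip_i\le I$ and $((I-p_i)f_i|f_i)\le2(k+1)\sqrt\theta$.
\end{lemma}

\begin{proof}
Put $r=k+1$, and let $\{e_i\}$ be the standard basis of $\mathbb C^r$. The algebra $\caln=\cala'\ot M_r$ acts on
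$H\ot\mathbb C^r$, and on the first two factors of $H\ot\mathbb C^r\ot\mathbb C^r$. The vectors $f=\sum_if_i\ot e_i$ and
$g=\sum_ix_0\ot e_i\ot e_i$ define functionals on $\caln$ at distance at most $r^2\theta$. So their representatives
$\hat f,\hat g$ in the standard form satisfy $\|\hat f-\hat g\|\le r\sqrt\theta$. There are partial isometries $u_1,u_2$
intertwining the actions of $\caln$ with $u_1\hat f=f$ and $u_2g=\hat g$. The contraction $v=u_1u_2$ is an intertwiner, and
so it has the form $v(x\ot e_i\ot e_j)=v_jx\ot e_i$ with $v_j\in\cala$ and $\sum_jv_jv_j^*\le I$. From
$\|vg-f\|\le r\sqrt\theta$, we get $\|v_ix_0-f_i\|\le r\sqrt\theta$. We put $p_i=v_iv_i^*$, to get
$(p_if_i|f_i)\ge|(f_i|v_ix_0)|^2\ge1-2r\sqrt\theta$.
\end{proof}

A {\sl Borchers triple} consists of a von Neumann algebra $\calm$ on a Hilbert space $H\ne\mathbb C$, a separating and cyclic
unit vector $x_0$, and a strongly continuous unitary representation $U(t,a)=e^{i(tP-aP_1)}$ of $\mathbb R^2$ such that
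$U(t,a)x_0=x_0$, $|P_1|\le P$ and
$$
U(t,a)\calm U(t,a)^*\subset\calm,\qquad |t|\le a.
$$
We say that it has {\sl mass gap} $m$ if the bottom $m$ of the spectrum of $P$ on $x_0^\perp$ is positive. In this case
$\calm$ is a factor of type ${\rm III}_1$ \cite{longo}. We put
$$
T_a=U(0,a),\qquad \phi_a(B)=T_aBT_a^*,\qquad \calm_a=\phi_a(\calm).
$$
The algebras $\calm_a$ decrease as $a$ increases. For $a>0$, we write $\varrho_a$ for the Choi functional of the
endomorphism $\phi_a$ of $\calm$.

Let $\Delta=e^{-K}$ and $J$ be the modular operator and conjugation of $(\calm,x_0)$. Borchers' theorem \cite{borchers} states that
$$
JU(z)J=U(-z),\quad \Delta^{it}U(z)\Delta^{-it}=U(\Lambda_tz),\quad
\Lambda_t=\begin{pmatrix}\cosh2\pi t&-\sinh2\pi t\\-\sinh2\pi t&\cosh2\pi t\end{pmatrix}.
$$
It follows that
\begin{equation}\label{geom}
J\calm_aJ=(\calm_{-a})',\qquad \Delta^{it}\calm_a\Delta^{-it}\subset\calm_{a\exp(-2\pi|t|)},\qquad a>0.
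\end{equation}
Fredenhagen's cluster theorem \cite{fredenhagen} states that
$|\omega(YW)-\omega(Y)\omega(W)|\le e^{-md}\|Y\|\|W\|$ whenever $Y$ commutes with $e^{itP}We^{-itP}$ for $|t|<d$. So we have
\begin{equation}\label{cluster}
|\omega(YW)-\omega(Y)\omega(W)|\le e^{-m(b-a)}\|Y\|\|W\|,\qquad Y\in(\calm_a)',\ W\in\calm_b,
\end{equation}
for $a<b$. The next lemma tells us that a distant translate of a vector with nearly sharp energy lies in a known part of the
spectrum of $K$.

\begin{lemma}\label{far}
For every bounded continuous function $g$ and $y\in H$, we have $\|g(K/a)T_ay-T_ag(2\pi P)y\|\to0$ as $a\to\infty$.
\end{lemma}

\begin{proof}
For real $s$, Borchers' theorem gives $T_a^*\Delta^{is/a}T_a=U(z_a)\Delta^{is/a}$, where $z_a=\Lambda_{s/a}(0,a)-(0,a)$ tends
to $(-2\pi s,0)$. So $T_a^*e^{-isK/a}T_a$ converges strongly to $e^{-2\pi isP}$ for each $s$. This means that
$T_a^*(K/a)T_a$ converges to $2\pi P$ in the strong resolvent sense.
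\end{proof}

We also need spectral cutoffs whose Fourier transforms have exponentially small tails.

\begin{lemma}\label{cutoff}
For each $n=1,2,\dots$, there is a continuous function $F_n:\mathbb R\to[0,1]$, equal to one on $[-n,n]$ and to zero outside
$[-3n,3n]$, such that
$$
e^{s\lambda}F_n(\lambda)=\int_{\mathbb R} h_s(t)e^{-i\lambda t}dt,\qquad s=0,\pm\tfrac12,
$$
with integrable functions $h_s$. For $s=\pm\frac12$ and $\tau>0$, we have
$$
\int_{\mathbb R}|h_s(t)|dt\le e^{2n},\qquad \int_{|t|>\tau}|h_s(t)|dt\le(4/\tau)^n.
$$
\end{lemma}

\begin{proof}
Let $F_n$ be the convolution of the indicator function of $[-2n,2n]$ with $n$ copies of the uniform probability density on
$[-1,1]$. Then we have
$$
h_s(t)=\frac{\sin2nz}{\pi z}\Big(\frac{\sin z}z\Big)^n,\qquad z=t-is,
$$
which is integrable. For $s=\pm\frac12$, we have $|\sin2nz|\le e^n$ and $|\sin z|\le\cosh\frac12$, and so
$|h_s(t)|\le\pi^{-1}(3.1)^n|z|^{-n-1}$. The first estimate follows from $|z|^{-n-1}\le2^{n-1}(t^2+\frac14)^{-1}$, and the
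second from $|z|\ge|t|$.
\end{proof}

For $B\in\calm$ and real $a$, it follows that
\begin{equation}\label{smear}
e^{s(K-a)}F_n(K-a)Bx_0=\Big(\int_{\mathbb R}h_s(t)e^{iat}\Delta^{it}B\Delta^{-it}dt\Big)x_0,\qquad s=0,\pm\tfrac12.
\end{equation}

We are ready to violate (\ref{ineq1}). A rare event $p$ on the left will prepare a vector on the right. We approximate this
vector by $k+1$ vectors $X_ix_0$ with $X_i\in\calm$, for which the vectors $X_i^*x_0$ are mutually orthogonal. This is
possible because the Tomita operator is unbounded. The vectors $X_i^*x_0$ will be localized so far on the left that they can be
distinguished there with an error much smaller than the probability of $p$.

\begin{theorem}\label{wedge}
There is an absolute constant $C$ with the following property. Suppose that $(\calm,x_0,U)$ is a Borchers triple with mass gap
$m$, and let $k\ge1$ and $\e>0$. Then there is $c>0$ such that, for every $a>0$, there are effects
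$p,p_0,\dots,p_k\in\calm'$ and $q_0,\dots,q_k\in\calm$ with $\sum_ip_i\le I$ satisfying
$$
\varrho_a(p)\ge ce^{-Ckma},\qquad
\sum_{i=0}^k\varrho_a\big(p(I-q_i)+(I-p_i)q_i\big)\le\e\,\varrho_a(p).
$$
In particular, $\varrho_a$ violates {\rm(\ref{ineq1})} for every $a>0$ and $k\ge1$.
\end{theorem}

\begin{proof}
We rescale $\mathbb R^2$ so that $2\pi m=1$. We fix the constants
$$
\tau=4e^{20},\qquad N_0=\lceil160\,e^{2\pi\tau}\rceil,\qquad N=N_0+10k,
$$
and $0<\delta\le\frac14$ with $36(k+1)\delta^2\le\e/8$. We take a unit vector $y$ in the spectral subspace of $2\pi P$ for the
interval $[1,1+\frac1{2(N+1)}]$, and $A\in\calm$ with $\|Ax_0-y\|\le\delta$. For every large integer $n$, we will construct
the effects $p,p_i$ in $(\calm_{-n})'$ and the effects $q_i$ in $\calm$, with $\omega$ in place of $\varrho_a$. The constants
implied by $O(\,\cdot\,)$ do not depend on $n$.

For $n\le b\le(N+1)n$, we put
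$$
\chi(b)=F_n(K-b)T_bAx_0,
$$
which belongs to $\calm x_0$ by (\ref{smear}). Let $g:\mathbb R\to[0,1]$ be continuous, equal to one on
$[1,1+\frac1{2(N+1)}]$, and zero when $|\lambda-1|\ge\frac1{N+1}$. Then $g(\lambda/b)\le F_n(\lambda-b)\le1$ and
$g(2\pi P)y=y$. By Lemma \ref{far}, we have
\begin{equation}\label{close}
\|\chi(b)-T_by\|\le2\delta,\qquad n\le b\le(N+1)n,
\end{equation}
for all large $n$. In particular, $\frac12\le\|\chi(b)\|\le2$.

We first define $p$. For $b=(N+1)n$, the identity (\ref{smear}) with $s=\frac12$ gives $Z\in\calm$ with
$\|Z\|\le e^{2n}\|A\|$ and
$$
\chi(b)=e^{b/2}\Delta^{1/2}Zx_0=e^{b/2}JZ^*Jx_0.
$$
So the operator $Y=e^{b/2}T_{-n}JZ^*JT_n$ belongs to $(\calm_{-n})'$, and $\|Y\|\le R$ with $R=e^{(N+5)n/2}\|A\|$. The
vector $x=Yx_0$ satisfies $\|x-T_{Nn}y\|\le2\delta$ by (\ref{close}). We put $p=R^{-2}Y^*Y$, so that
\begin{equation}\label{herald}
R^2\omega(pB)=(Bx|x)\quad (B\in\calm),\qquad R^2\omega(p)\ge\tfrac14.
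\end{equation}

Next, we define $q_i$. For $j=0,\dots,k$, we put
$$
b_j=(N-10j)n,\qquad \chi_j=\chi(b_j),\qquad s_j=\|\Delta^{1/2}\chi_j\|,\qquad \eta_j=s_j^{-1}\Delta^{1/2}\chi_j.
$$
The vector $\chi_j$ lies in the spectral subspace of $K$ for $[b_j-3n,b_j+3n]$, and these intervals are disjoint. So
$\eta_0,\dots,\eta_k$ are orthonormal, and
\begin{equation}\label{sj}
\tfrac12e^{-(b_j+3n)/2}\le s_j\le2e^{-(b_j-3n)/2}.
\end{equation}
In particular, $s_0/s_j\le4e^{-2n}$ for $j\ge1$. With a primitive $(k+1)$-th root of unity $\zeta$, we take $X_i\in\calm$ such that
$$
X_ix_0=\sum_{j=0}^k\zeta^{ij}\frac{s_0}{s_j}\chi_j,\qquad i=0,\dots,k.
$$
Then $\|X_ix_0-x\|\le4\delta+8ke^{-2n}\le5\delta$ for large $n$. We also have
\begin{equation}\label{partner}
X_i^*x_0=J\Delta^{1/2}X_ix_0=\sqrt{k+1}\,s_0f_i,\qquad f_i=\frac1{\sqrt{k+1}}J\sum_{j=0}^k\zeta^{ij}\eta_j,
\end{equation}
where $f_0,\dots,f_k$ are orthonormal. We put $q_i=X_iX_i^*(\delta^2I+X_iX_i^*)^{-1}$. Then
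$$
q_i\le\delta^{-2}X_iX_i^*,\qquad X_i^*(I-q_i)X_i=\delta^2X_i^*X_i(\delta^2I+X_i^*X_i)^{-1}\le\delta^2I.
$$
The second relation gives $\|(I-q_i)^{1/2}x\|\le\delta+\|X_ix_0-x\|\le6\delta$, and so (\ref{herald}) implies
\begin{equation}\label{err1}
R^2\omega(p(I-q_i))\le36\delta^2.
\end{equation}

It remains to define $p_i$. We have
$$
\eta_j=s_j^{-1}e^{-b_j/2}\,e^{-(K-b_j)/2}F_n(K-b_j)\phi_{b_j}(A)x_0,
$$
and $s_j^{-1}e^{-b_j/2}\le2e^{3n/2}$ by (\ref{sj}). We apply (\ref{smear}) with $s=-\frac12$, and split the integral at
$|t|=\tau$. Since $b_je^{-2\pi\tau}\ge160n$, it follows from (\ref{geom}) and Lemma \ref{cutoff} that there is
$Z_j\in\calm_{160n}$ with
$$
\|Z_j\|=O(e^{7n/2}),\qquad \|\eta_j-Z_jx_0\|\le2e^{3n/2}(4/\tau)^n\|A\|=O(e^{-18n}).
$$
Taking linear combinations of the operators $JZ_jJ$, we get $Y_i\in(\calm_{-160n})'$ with $\|Y_i\|=O(e^{7n/2})$ and
$\|f_i-Y_ix_0\|=O(e^{-18n})$. Let $W\in\calm_{-n}$ be a contraction. Because $159/2\pi>25$, the estimate (\ref{cluster}) gives
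$$
\begin{aligned}
(Wf_i|f_j)&=\omega(Y_j^*Y_iW)+O(e^{-18n})\\
&=\omega(Y_j^*Y_i)\omega(W)+O(e^{7n-25n})+O(e^{-18n})=\delta_{ij}\,\omega(W)+O(e^{-18n}),
\end{aligned}
$$
uniformly in $W$. By Lemma \ref{distinguish}, there are effects $p_i\in(\calm_{-n})'$ with $\sum_ip_i\le I$ and
$((I-p_i)f_i|f_i)=O(e^{-9n})$. We note that $R^2s_0^2\le4e^{8n}\|A\|^2$ by (\ref{sj}). Using
$q_i\le\delta^{-2}X_iX_i^*$ and (\ref{partner}), we obtain
\begin{equation}\label{err2}
R^2\omega((I-p_i)q_i)\le\delta^{-2}(k+1)R^2s_0^2\,((I-p_i)f_i|f_i)=O(e^{-n}).
\end{equation}

By (\ref{herald}), (\ref{err1}) and (\ref{err2}), there is $n_0$ such that
$$
\sum_i\omega\big(p(I-q_i)+(I-p_i)q_i\big)\le\frac{\e}{4R^2}\le\e\,\omega(p),\qquad
\omega(p)\ge\frac{e^{-(N+5)n}}{4\|A\|^2},
$$
for all $n\ge n_0$. For a given $a>0$, we take $n=\max\{n_0,\lceil a\rceil\}$ and apply $\phi_n$ to all the effects. This
preserves $\omega$, and gives effects in $\calm'$ and in $\calm_n\subset\phi_a(\calm)$. Going back to the original units, we get
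the conclusion with $C=2\pi(N_0+15)$.
\end{proof}

We denote by $\beta(a)$ the supremum of $\varrho_a(A_1(B_1+B_2)+A_2(B_1-B_2))$ over all self-adjoint contractions
$A_1,A_2\in\calm'$ and $B_1,B_2\in\calm$. The upper bound in the following goes back to Summers and Werner \cite{sw87}.

\begin{corollary}\label{beta}
For every Borchers triple with mass gap $m$, there is $c>0$ such that
$$
2+ce^{-Cma}\le\beta(a)\le2+4e^{-ma},\qquad a>0.
$$
\end{corollary}

\begin{proof}
The lower bound follows from Theorem \ref{wedge} with $k=1$ and $\e=\frac12$, together with (\ref{chsh}). The upper bound
follows from (\ref{cluster}), because a product state gives a value at most $2$.
\end{proof}

\section{Local algebras}\label{sec_c}

By a {\sl net}, we mean a family of von Neumann algebras $\calm(O)$ on $H$, indexed by the bounded open subsets $O$ of the
Minkowski space $\mathbb R^{1+d}$ with $d\ge1$, which increases with $O$, and such that the algebras of spacelike separated
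regions commute. We also require a strongly continuous unitary representation $U$ of the translations, with joint spectrum in
the closed forward light cone, such that $U(z)\calm(O)U(z)^*=\calm(O+z)$, and a unit vector $x_0$ fixed by $U$. We write $P$ for
the generator of the time translations.

Let $\calm$ and $\caln$ be generated by the local algebras inside the wedges $z^1>|z^0|$ and $z^1<-|z^0|$, respectively.
Suppose that $x_0$ is separating and cyclic for $\calm$, and that $P$ has a mass gap. Then we get a Borchers triple from the
translations in the first two coordinates. The relation $\caln=\calm'$ is called {\sl wedge duality}. All of these hold for the
massive free scalar field, and wedge duality holds under general conditions for Wightman fields \cite{bw}. So the following answers
\cite[Problem 12]{kw}.

\begin{corollary}\label{problem}
Suppose that a net has a mass gap and satisfies wedge duality, and $x_0$ is separating and cyclic for $\calm$. For every $a>0$,
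there are bounded regions in opposite wedges at distance $a$ on whose algebras the vacuum $\omega$ violates the CHSH inequality.
\end{corollary}

\begin{proof}
By Kaplansky's density theorem, the self-adjoint contractions in a wedge algebra are strong limits of self-adjoint contractions
in the local algebras inside the wedge. A strict violation, as given by Corollary \ref{beta}, survives this approximation.
\end{proof}

The regions in Corollary \ref{problem} depend on $a$. In the rest of this section, the regions are given in advance, and we need
no mass gap, duality or cyclicity. We denote by $D_\lambda$ the double cone $|z^0|+|\vec z\,|<\lambda$, and consider the following
condition on a net.
\begin{itemize}
\item[(E)] There are numbers $\lambda_j\downarrow0$, unitaries $u_j$ and projections $e_j$ in $\calm(D_{\lambda_j})$ such that
$u_jx_0$ is in the domain of $P$, and
$$
\omega(e_j)\to1,\qquad \omega(u_j^*e_ju_j)\to0,\qquad \lambda_j\log(1+\|Pu_jx_0\|)\to0.
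$$
\end{itemize}
Here the unitary $u_j$ writes a bit which the projection $e_j$ reads. The uncertainty principle suggests an energy of order
$1/\lambda_j$ for this, while (E) allows any subexponential growth. Under (E), every region holds many more
distinguishable excitations than any power of their energy.

\begin{lemma}\label{code}
Suppose that a net satisfies {\rm(E)}, $O$ is a nonempty bounded open region and $\gamma>0$. Then there are arbitrarily large
even $n$, unitaries $w_1,\dots,w_n\in\calm(O)$ and operators $v_1,\dots,v_n\in\calm(O)$ such that
$$
\sum_{i=1}^nv_iv_i^*=I,\qquad (w_ix_0|v_ix_0)\ge n^{-\gamma},\qquad \|Pw_ix_0\|\le n^\gamma.
$$
\end{lemma}

\begin{proof}
We drop the index $j$ in (E), and put $\delta=\max\{1-\omega(e),\omega(u^*eu),\lambda\}$, which tends to zero. We define
$$
h_0=(\delta I+(1-2\delta)e)^{1/2},\qquad h_1=u^*(I-h_0^2)^{1/2}u.
$$
Then we have $\sum_{b=0}^1(u^bh_b)(u^bh_b)^*=I$ and
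$$
\omega(\log h_b)\ge\tfrac12(\log(1-\delta)+\delta\log\delta)\to0,\qquad b=0,1.
$$
There is $c>0$ such that, for small $\lambda$, the region $O$ contains $M=\lfloor c/\lambda\rfloor$ translates of $D_\lambda$ whose
centers lie $3\lambda$ apart on a spatial line. We denote by $u_l$ and $h_{b,l}$ the corresponding translates of $u$ and $h_b$.
Operators with different indices $l$ commute. We put $n=2^M$, and for $i=(i_1,\dots,i_M)\in\{0,1\}^M$,
$$
w_i=\prod_{l=1}^Mu_l^{i_l},\qquad v_i=\prod_{l=1}^Mu_l^{i_l}h_{i_l,l}.
$$
Then $\sum_iv_iv_i^*=I$, and Jensen's inequality gives
$$
(w_ix_0|v_ix_0)=\omega\Big(\prod_lh_{i_l,l}\Big)\ge\exp\Big(\sum_l\omega(\log h_{i_l})\Big)=e^{-o(M)}.
$$
For $|t|<\lambda$, the operator $e^{itP}u_le^{-itP}$ commutes with $u_{l'}$ whenever $l'\ne l$. We replace the factors of $w_i$ by
their time translates one by one, to get
$$
\|(e^{itP}-I)w_ix_0\|\le M\|(e^{itP}-I)ux_0\|\le M|t|\,\|Pux_0\|.
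$$
Therefore, $w_ix_0$ is in the domain of $P$, and $\|Pw_ix_0\|\le M\|Pux_0\|\le e^{o(M)}$.
\end{proof}

The next lemma is a quantitative form of the Reeh--Schlieder theorem. Its proof uses Carleman's classical formula for recovering an
analytic function from its values on a part of the boundary.

\begin{lemma}\label{rs}
Suppose that $O_1$ and $O_2$ are nonempty bounded open regions. Then there are a nonempty open $O\subset O_2$ and a constant $C_1$
with the following property. For every $0<\eta\le\frac12$ and every contraction $V\in\calm(O)$ with $Vx_0$ in the domain of $P$,
there is $Y\in\calm(O_1)$ such that
$$
\|Yx_0-Vx_0\|\le C_1\eta(1+\|PVx_0\|),\qquad \|Y\|\le\eta^{-C_1/\eta}.
$$
\end{lemma}

\begin{proof}
We take a vector $z$ which moves a point of $O_2$ to a point of $O_1$, and write $z=z_--z_+$ with future directed timelike
vectors $z_\pm$. There are a ball $O\subset O_2$ and $0<\e\le1$ such that $O+z+sz_++tz_-\subset O_1$ for $|s|,|t|\le\e$. We have
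$U(sz_\pm)=e^{isQ_\pm}$, where $Q_\pm$ are functions of the energy and momentum with $0\le Q_\pm\le C_2P$ for a constant $C_2$.

Let $\zeta=\pm1+i\eta$, and let $\kappa$ be the Poisson kernel of the upper half plane at $\zeta$. The harmonic measure
$\theta=\int_{-\e}^\e\kappa$ is at least $2\e\eta/5\pi$. Let $G$ be the outer function whose modulus on the real line is
$\eta^{-1/\theta}$ on $[-\e,\e]$ and one elsewhere, so that $|G(\zeta)|=1/\eta$. For $\lambda\ge0$, the Poisson formula for the
bounded analytic function $G(s)e^{i\lambda s}$ gives
$$
\Big|e^{i\lambda\zeta}-\int_{-\e}^\e h_\pm(s)e^{i\lambda s}ds\Big|\le\eta,\qquad h_\pm(s)=\frac{G(s)\kappa(s)}{G(\zeta)},
$$
and we have $\int_{-\e}^\e|h_\pm|\le\eta^{-1/\theta}$. We put
$$
Y=\int_{-\e}^\e\int_{-\e}^\e h_+(s)h_-(t)\,U(z+sz_++tz_-)VU(z+sz_++tz_-)^*\,ds\,dt.
$$
Then $Y\in\calm(O_1)$ and $\|Y\|\le\eta^{-5\pi/\e\eta}$. By the spectral theorem, $Yx_0$ is within $2\eta+\eta^2$ of
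$$
U(z)e^{i(1+i\eta)Q_+}e^{i(-1+i\eta)Q_-}Vx_0=e^{-\eta(Q_++Q_-)}Vx_0,
$$
and this vector is within $2C_2\eta\|PVx_0\|$ of $Vx_0$.
\end{proof}

Thus superpositions of $n$ excitations in $O_2$ can be prepared from $O_1$ with a probability whose logarithm is much smaller than
$\sqrt n$ in modulus. This is what we need to violate (\ref{ineq2}).

\begin{theorem}\label{local}
Suppose that a net satisfies {\rm(E)}, and $O_1,O_2$ are spacelike separated nonempty bounded open regions. For every $k\ge1$, there
are $n$, $s$, effects $p_\sigma\in\calm(O_1)$ and self-adjoint contractions $B_g\in\calm(O_2)$ for which the vacuum $\omega$ violates
{\rm(\ref{ineq2})}. The ratio of the left side to the right side can be made arbitrarily large.
\end{theorem}

\begin{proof}
We take $O\subset O_2$ from Lemma \ref{rs}, and $w_i,v_i\in\calm(O)$ from Lemma \ref{code} with $\gamma=1/12$ and a large $n$.
We apply Lemma \ref{rs} to $w_i$ with $\eta=n^{-1/4}$. This gives $Y_i\in\calm(O_1)$ with $\|Y_i\|\le\exp(C_1n^{1/4}\log n)$, such
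that the vectors $y_i=Y_ix_0$ satisfy $\|y_i-w_ix_0\|\le2C_1n^{-1/6}$. For large $n$, it follows that
\begin{equation}\label{overlap}
\|y_i\|\le2,\qquad {\rm Re}\,(y_i|v_ix_0)\ge\tfrac12n^{-1/12}.
\end{equation}
With $R=\sqrt n\exp(C_1n^{1/4}\log n)$, we put
$$
Y_\sigma=\frac1{\sqrt n}\sum_{i=1}^n\sigma_iY_i,\qquad p_\sigma=R^{-2}Y_\sigma^*Y_\sigma,\qquad B_g=\sum_{i,j=1}^ng_{ij}v_iv_j^*.
$$
Then $p_\sigma$ is an effect. The operator $B_g$ is a self-adjoint contraction, because $g$ is a self-adjoint unitary and
$\sum_iv_iv_i^*=I$. By locality, we have $R^2\omega(p_\sigma B_g)=(B_gY_\sigma x_0|Y_\sigma x_0)$. We average first over $\sigma$ and
then over $g$ by (\ref{match}), to get
$$
\begin{aligned}
R^2\,\E_{\sigma,g}(g\sigma|\sigma)\,\omega(p_\sigma B_g)
&=\frac2n\,\E_g\sum_{i\ne j}g_{ij}(B_gy_i|y_j)\\
&=\frac2{n(n-1)}\sum_{i\ne j}\big[(v_i^*y_i|v_j^*y_j)+(v_j^*y_i|v_i^*y_j)\big].
\end{aligned}
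$$
We note that $\sum_{i,j}\|v_j^*y_i\|^2=\sum_i\|y_i\|^2\le4n$. So the second terms in the last sum contribute at most $4n$ in modulus,
and the first terms contribute at least $\|\sum_iv_i^*y_i\|^2-4n$. Pairing with $x_0$ and using (\ref{overlap}), we have
$\|\sum_iv_i^*y_i\|\ge\frac12n^{11/12}$. Therefore, the left side of (\ref{ineq2}) is at least $\frac14n^{-1/6}R^{-2}$ for large $n$.

On the other hand, we have $R^2\,\E_\sigma\,\omega(p_\sigma)=\frac1n\sum_i\|y_i\|^2\le4$. With $s=2\log R$, the right side of
(\ref{ineq2}) is at most
$$
\frac{80k^2\log R}{\sqrt n}\,R^{-2}=O(n^{-1/4}\log n)\,R^{-2}.
$$
The ratio of the two sides tends to infinity with $n$.
\end{proof}

\section{Free fields and dilation covariant fields}\label{sec_d}

We say that a net is {\sl dilation covariant} if there are unitaries $W_\lambda$ for $\lambda>0$ such that $W_\lambda x_0=x_0$,
$W_\lambda\calm(O)W_\lambda^*=\calm(\lambda O)$ and $W_\lambda^*PW_\lambda=\lambda^{-1}P$.

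\begin{proposition}\label{examples}
Each of the following nets satisfies {\rm(E)}:
\begin{enumerate}
\item[{\rm(i)}] the net of the free scalar field with mass $m>0$, in any dimension;
\item[{\rm(ii)}] a dilation covariant net for which $\calm(D_1)$ is properly infinite.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), let $\Phi$ and $\Pi$ be the field and its momentum at time zero, and put $\mu=(m^2-\nabla^2)^{1/2}$ on $L^2(\mathbb R^d)$. We fix
a real smooth function $f$ with compact support in the open unit ball and $\|f\|_2=1$, and put
$f_\lambda=\lambda^{-d/2}f(\,\cdot\,/\lambda)$. The algebra $\calm(D_\lambda)$ contains the unitary $u=\exp(-i\lambda^{-1}\Pi(f_\lambda))$
and the spectral projection $e$ of $\Phi(f_\lambda)$ for $(-\infty,\frac1{2\lambda})$. In the vacuum, $\Phi(f_\lambda)$ is a centered
Gaussian variable with variance $\frac12(\mu^{-1}f_\lambda|f_\lambda)\le\frac1{2m}$, and we have
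$u^*\Phi(f_\lambda)u=\Phi(f_\lambda)+\lambda^{-1}I$. So $\omega(e)\to1$ and $\omega(u^*eu)\to0$ as $\lambda\to0$. The vector $ux_0$ is the
coherent vector of $\psi=2^{-1/2}\lambda^{-1}\mu^{1/2}f_\lambda$, and so
$$
\|Pux_0\|^2=(\mu\psi|\psi)^2+\|\mu\psi\|^2
$$
is bounded by a polynomial in $1/\lambda$.

For (ii), let $\delta>0$ be given. We write $I$ as the sum of a sequence of mutually orthogonal equivalent projections in $\calm(D_1)$. Let
$e$ be the sum of the first $l$ of them, where $l$ is so large that $\omega(e)>1-\delta$. There is a unitary $e^{iA}$, with a self-adjoint
$A\in\calm(D_1)$, which exchanges these with the next $l$ projections. Then $\omega(e^{-iA}\,e\,e^{iA})<\delta$. We average the time translates
of $A$ against a smooth probability density concentrated near zero, to get a self-adjoint $A_1\in\calm(D_2)$. When the density is sufficiently
concentrated, the unitary $u=e^{iA_1}$ still satisfies $\omega(u^*eu)<\delta$, by strong continuity. The map $t\mapsto e^{itP}ue^{-itP}$ is
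Lipschitz in norm, and so $ux_0$ is in the domain of $P$. Conjugation by $W_\lambda$ moves $u$ and $e$ into $\calm(D_{2\lambda})$. It keeps the
two probabilities, and multiplies $\|Pux_0\|$ by $\lambda^{-1}$. We get (E) by letting $\delta\to0$, with $\lambda$ sufficiently small for each
$\delta$.
\end{proof}

We combine this with Propositions \ref{bell2} and Theorem \ref{local}, to get the following:

\begin{corollary}
For the nets in Proposition \ref{examples}, the vacuum has no local hidden variable model between any two spacelike separated nonempty open
regions. For each $k$, there are finitely many projective measurements in the two regions whose vacuum correlations cannot be reproduced by
any state with Schmidt number at most $k$.
\end{corollary}

Three questions remain. First, our constant $C$ in Corollary \ref{beta} is very large, and we do not know the true rate of decay of $\beta(a)-2$,
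even for the free field. Second, the number of settings in Theorem \ref{local} depends on the regions. We do not know whether the CHSH inequality
is violated between two regions of fixed size at every distance. Finally, we do not know whether (E) can be replaced in Theorem \ref{local} by the
sole assumption that all local algebras are properly infinite.

\begin{thebibliography}{99}

\bibitem{araki}
H. Araki, {\it Some properties of modular conjugation operator of von Neumann algebras and a non-commutative Radon--Nikodym theorem with a chain rule},
Pacific J. Math. {\bf 50} (1974), 309--354.

\bibitem{bjk}
Z. Bar-Yossef, T. S. Jayram and I. Kerenidis, {\it Exponential separation of quantum and classical one-way communication complexity},
SIAM J. Comput. {\bf 38} (2008), 366--384.

\bibitem{bkr}
R. Ber, O. Kenneth and B. Reznik, {\it Superoscillations underlying remote state preparation for relativistic fields},
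Phys. Rev. A {\bf 91} (2015), 052312.

\bibitem{bw}
J. J. Bisognano and E. H. Wichmann, {\it On the duality condition for a Hermitian scalar field},
J. Math. Phys. {\bf 16} (1975), 985--1007.

\bibitem{bonami}
A. Bonami, {\it \'Etude des coefficients de Fourier des fonctions de $L^p(G)$},
Ann. Inst. Fourier {\bf 20} (1970), 335--402.

\bibitem{borchers}
H.-J. Borchers, {\it The CPT-theorem in two-dimensional theories of local observables},
Commun. Math. Phys. {\bf 143} (1992), 315--332.

\bibitem{bpagms}
N. Brunner, S. Pironio, A. Ac\'in, N. Gisin, A. A. M\'ethot and V. Scarani, {\it Testing the dimension of Hilbert spaces},
Phys. Rev. Lett. {\bf 100} (2008), 210503.

\bibitem{brsw}
H. Buhrman, O. Regev, G. Scarpa and R. de Wolf, {\it Near-optimal and explicit Bell inequality violations},
Theory Comput. {\bf 8} (2012), 623--645.

\bibitem{choi}
M.-D. Choi, {\it Completely positive linear maps on complex matrices},
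Linear Alg. Appl. {\bf 10} (1975), 285--290.

\bibitem{chsh}
J. F. Clauser, M. A. Horne, A. Shimony and R. A. Holt, {\it Proposed experiment to test local hidden-variable theories},
Phys. Rev. Lett. {\bf 23} (1969), 880--884.

\bibitem{eberhard}
P. H. Eberhard, {\it Background level and counter efficiencies required for a loophole-free Einstein--Podolsky--Rosen experiment},
Phys. Rev. A {\bf 47} (1993), R747--R750.

\bibitem{fredenhagen}
K. Fredenhagen, {\it A remark on the cluster theorem},
Commun. Math. Phys. {\bf 97} (1985), 461--463.

\bibitem{gkkrw}
D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz and R. de Wolf, {\it Exponential separation for one-way quantum communication complexity, with applications to cryptography},
SIAM J. Comput. {\bf 38} (2008), 1695--1708.

\bibitem{hc}
H. Halvorson and R. Clifton, {\it Generic Bell correlation between arbitrary local algebras in quantum field theory},
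J. Math. Phys. {\bf 41} (2000), 1711--1717.

\bibitem{hks}
K. H. Han, S.-H. Kye and E. St\o rmer, {\it Infinite dimensional analogues of Choi matrices},
arXiv 2311.18240.

\bibitem{hardy}
L. Hardy, {\it Nonlocality for two particles without inequalities for almost all entangled states},
Phys. Rev. Lett. {\bf 71} (1993), 1665--1668.

\bibitem{hqbb}
F. Hirsch, M. T. Quintino, J. Bowles and N. Brunner, {\it Genuine hidden quantum nonlocality},
Phys. Rev. Lett. {\bf 111} (2013), 160402.

\bibitem{hs}
S. Hollands and K. Sanders, ``Entanglement Measures and Their Properties in Quantum Field Theory'',
Springer, 2018.

\bibitem{hsr}
M. Horodecki, P. W. Shor and M. B. Ruskai, {\it Entanglement breaking channels},
Rev. Math. Phys. {\bf 15} (2003), 629--641.

\bibitem{kk}
M. Kian and F. Kittaneh, {\it Finite-corner reconstruction and separation for cones of normal maps},
arXiv 2609.04889.

\bibitem{kw}
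O. Kr\"uger and R. F. Werner, {\it Some open problems in quantum information theory},
arXiv quant-ph/0504166.

\bibitem{longo}
R. Longo, {\it Notes on algebraic invariants for non-commutative dynamical systems},
Commun. Math. Phys. {\bf 69} (1979), 195--207.

\bibitem{massar}
S. Massar, {\it Nonlocality, closing the detection loophole, and communication complexity},
Phys. Rev. A {\bf 65} (2002), 032121.

\bibitem{mr}
M. Musat and M. R\o rdam, {\it Entanglement in $C^*$-algebras: tensor products of state spaces},
arXiv 2512.10410.

\bibitem{popescu}
S. Popescu, {\it Bell's inequalities and density matrices: revealing ``hidden'' nonlocality},
Phys. Rev. Lett. {\bf 74} (1995), 2619--2622.

\bibitem{ps}
R. T. Powers and E. St\o rmer, {\it Free states of the canonical anticommutation relations},
Commun. Math. Phys. {\bf 16} (1970), 1--33.

\bibitem{rs}
H. Reeh and S. Schlieder, {\it Bemerkungen zur Unit\"ar\"aquivalenz von Lorentzinvarianten Feldern},
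Nuovo Cimento {\bf 22} (1961), 1051--1068.

\bibitem{rrs}
B. Reznik, A. Retzker and J. Silman, {\it Violating Bell's inequalities in vacuum},
Phys. Rev. A {\bf 71} (2005), 042104.

\bibitem{ssz}
\L. Skowronek, E. St\o rmer and K. \.Zyczkowski, {\it Cones of positive maps and their duality relations},
J. Math. Phys. {\bf 50} (2009), 062106.

\bibitem{sw87}
S. J. Summers and R. Werner, {\it Bell's inequalities and quantum field theory. I, II},
J. Math. Phys. {\bf 28} (1987), 2440--2447, 2448--2456.

\bibitem{sw87b}
S. J. Summers and R. Werner, {\it Maximal violation of Bell's inequalities is generic in quantum field theory},
Commun. Math. Phys. {\bf 110} (1987), 247--259.

\bibitem{sw95}
S. J. Summers and R. F. Werner, {\it On Bell's inequalities and algebraic invariants},
Lett. Math. Phys. {\bf 33} (1995), 321--334.

\bibitem{th}
B. M. Terhal and P. Horodecki, {\it Schmidt number for density matrices},
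Phys. Rev. A {\bf 61} (2000), 040301.

\bibitem{uhlmann}
A. Uhlmann, {\it The ``transition probability'' in the state space of a $*$-algebra},
Rep. Math. Phys. {\bf 9} (1976), 273--279.

\bibitem{lssw}
L. van Luijk, R. Schwonnek, A. Stottmeister and R. F. Werner, {\it The Schmidt rank for the commuting operator framework},
arXiv 2307.11619.

\bibitem{vw}
R. Verch and R. F. Werner, {\it Distillability and positivity of partial transposes in general quantum field systems},
Rev. Math. Phys. {\bf 17} (2005), 545--576.

\end{thebibliography}
\end{document}
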